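\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{protocol}{Protocol}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\title{Larger Progression-Free Sets from Better\\ Promise-Equality Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How dense can a subset of $[N]$ be if it contains no $k$-term arithmetic progression?
For $k\ge5$ the best answer so far has been Rankin's construction from 1961. Its density is
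$2^{-(R_k+o(1))(\log N)^{1/t}}$, where $t=\lceil\log k\rceil$ and $R_k=t2^{(t-1)/2}$, and later work
changed only the $o(1)$ term. We improve the leading constant for every $k\ge5$. The new constant is
always at most $0.84R_k$, and it is $O(k^{3/8}\log^3k)$, whereas $R_k$ has order $k^{1/2}\log k$.

The construction is a communication protocol. Each of $k$ players holds one term of an arithmetic
progression, and they must decide whether all the terms are equal. Most of the communication in Rankin's
solution is spent on carries. Linial and Shraibman showed, in the number-on-the-forehead model, that
carries become cheaper when the players have information in common. Our players have none at the outset.
We show that they can create it at a low price, after which the carries are almost free.
\end{abstract}

\section{Introduction}

Fix $k\ge3$, and let $\rho_k(N)$ be the largest density of a subset of $[N]:=\{0,\dots,N-1\}$ that
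contains no nonconstant $k$-term arithmetic progression. Erd\H{o}s and Tur\'an \cite{ET} began the study of
this quantity in connection with van der Waerden's theorem \cite{vdW}, and Szemer\'edi \cite{Sz} proved
that it tends to zero.\footnote{Logarithms are binary. The terms $o(1)$ refer to $N\to\infty$ with $k$ fixed.}

The rate of decay is still unknown, but the upper bounds have lately advanced a great deal. Kelley and Meka
\cite{KM} proved that $\rho_3(N)\le 2^{-(\log N)^{\Omega(1)}}$. Leng, Sah and Sawhney \cite{LSS} improved the
bounds for $k\ge5$, and a recent preprint \cite{OAI} announces quasipolynomial bounds for every $k$.

Lower bounds have been much more stable. For $k=3$, Behrend \cite{Be} showed in 1946 that
\[
\rho_3(N)\ge 2^{-(2\sqrt2+o(1))\sqrt{\log N}}.
\]
Elkin \cite{El} and Green and Wolf \cite{GW} refined the error term. The constant $2\sqrt2$ stood until 2024, when
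Elsholtz, Hunter, Proske and Sauermann \cite{EHPS} lowered it to $2.667$; see Elsholtz and Roth \cite{ER} for
further progress. For $k\ge5$ there are far denser sets. Throughout the paper we write
\[
t=\lceil\log k\rceil,\qquad R_k=t\,2^{(t-1)/2}.
\]
Rankin's construction \cite{Ra}, which was rediscovered by {\L}aba and Lacey \cite{LL}, gives
\begin{equation}\label{eq:rankin}
\rho_k(N)\ge 2^{-(R_k+o(1))(\log N)^{1/t}}.
\end{equation}
O'Bryant \cite{OB} improved the error term in \eqref{eq:rankin}. To our knowledge, the constant $R_k$ has not
been improved for any $k\ge5$. We improve it for all of them, and by a power of $k$ when $k$ is large.

\begin{theorem}\label{thm:sets}
For every $k\ge5$ there is a constant $C_k$ such that
\[
\rho_k(N)\ge 2^{-(C_k+o(1))(\log N)^{1/t}}.
\]
These constants satisfy $C_k\le0.84R_k$ for all $k\ge5$, and $C_k=O(k^{3/8}\log^3k)$ as $k\to\infty$.
\end{theorem}

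For comparison, $R_k=\Theta(k^{1/2}\log k)$. Here are some of the first values.
\[
\begin{array}{c|cccc}
k & 5,6,7 & 8 & 9 & 16\\ \hline
R_k & 6 & 6 & 11.31\ldots & 11.31\ldots\\
C_k\le & 5.02 & 4.65 & 8.57 & 7.68
\end{array}
\]

\subsection{The Computational Perspective}

Consider $k$ players $P_0,\dots,P_{k-1}$. Player $P_i$ knows a number $n_i\in[N]$ and none of the other
inputs. The players are promised that $n_0,\dots,n_{k-1}$ is an arithmetic progression, and they have to decide
whether it is constant. This \emph{promise-equality} problem is implicit in the work of Chandra, Furst and Lipton
\cite{CFL}. Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS} study it explicitly.

All our protocols have the following form. The players agree on a family $\cS$ of sets whose union is $[N]$.
Player $P_0$ names any member of $\cS$ that contains $n_0$. Each of the others answers with one bit, which says
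whether this set contains their number too, and they accept if all the answers are positive. We call this a
\emph{one-round protocol}. Its \emph{complexity} is $\log|\cS|$, so we do not count the $k-1$ answers. The link
with Theorem~\ref{thm:sets} is immediate from the definition.

\begin{claim}[see \cite{CFL,HPSSS}]\label{claim}
\leavevmode
\begin{enumerate}
\item A one-round protocol is correct if and only if no member of $\cS$ contains a nonconstant $k$-term arithmetic
progression.
\item If there is a correct one-round protocol of complexity $D$, then $\rho_k(N)\ge2^{-D}$.
\end{enumerate}
\end{claim}

The problem is of interest for several reasons.
\begin{itemize}
\item It captures the coloring question as well as the density question. A protocol of complexity $D$ colors $[N]$
with $2^D$ colors so that no $k$-term progression is monochromatic. Thus it bounds the van der Waerden numbers
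from below when the number of colors is large.
\item The first protocols for exactly-$N$ in the number-on-the-forehead (NOF) model were obtained by a reduction to
it \cite{CFL}.
\item It has resisted the idea that improved those protocols. Linial and Shraibman \cite{LS} observed that the carries
in a base-$q$ addition need not be transmitted in full. It is enough to pay for their entropy given the information
that the players share. This led to larger corner-free sets in the plane \cite{LS,Gr} and in higher dimensions
\cite{HPSSS}. But NOF players see overlapping parts of the input, and our players do not, so
\eqref{eq:rankin} was left untouched.
\end{itemize}

Like that of \cite{LS}, our protocol saves on the carries. In a preliminary step the players make sure that their
numbers agree approximately at each of the relevant scales. Given this common knowledge, the carries cost only a
constant number of bits altogether. The preliminary step has carries of its own, but it does not have to remove them.
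It only has to force them into a recurrent pattern, and this is cheaper. The outcome is the following theorem, which
implies Theorem~\ref{thm:sets} by Claim~\ref{claim}.

\begin{theorem}\label{thm:protocol}
For every $k\ge5$, promise-equality for $k$-term arithmetic progressions in $[N]$ has a one-round protocol of
complexity at most
\[
(C_k+o(1))(\log N)^{1/t},
\]
where $C_k\le0.84R_k$ and $C_k=O(k^{3/8}\log^3k)$.
\end{theorem}

\section{Proof of Theorem \ref{thm:protocol}}

Following Rankin, we solve a more general problem. A \emph{progression of degree $m$} is a sequence
$p(0),\dots,p(k-1)$, where $p$ is a real polynomial of degree at most $m$. A sequence of vectors is such a progression
if each of its coordinates is. Let $\Eq(m,N)$ be the equality problem for $n_0,\dots,n_{k-1}\in[N]$ under the promise
that they form a progression of degree $m$. Let $D_m(N)$ be the least complexity of a one-round protocol for it.
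Our goal is to bound $D_1(N)$. The family of singletons shows that $D_m(N)\le\log N$ for every $m$.

We write $\{x\}$ for the fractional part of $x$, $\|x\|$ for its distance from $\Z$, and $|v|$ for the Euclidean norm
of a vector. A polynomial $F(z)=\sum_aF_az^a$ acts on sequences by $(Fy)(i)=\sum_aF_a\,y(i+a)$, and
$\|F\|_1=\sum_a|F_a|$. We say that $F$ \emph{annihilates} $y$ if $(Fy)(i)=0$ for every $i$ at which the sum is defined.
Thus the progressions of degree $m$ are exactly the sequences of length $k$ that $(1-z)^{m+1}$ annihilates.

The starting point is Rankin's protocol for vectors. Assume that $2m<k$.

\bigskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
\begin{protocol}\label{prot:vector}
\textsf{Equality of $v_0,\dots,v_{k-1}\in[q]^d$ that form a progression of degree $m$}
\begin{enumerate}
\item Each player $P_i$ computes $|v_i|^2$.
\item The players run an optimal protocol for $\Eq(2m,dq^2)$ on these numbers.
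\end{enumerate}
\end{protocol}
\end{minipage}}
\bigskip

The numbers $|v_i|^2$ are the values of a polynomial of degree at most $2m$. If they are all equal, this polynomial is
constant, because $2m<k$. A sum of squares of real polynomials is constant only if each of them is constant. Hence
Protocol~\ref{prot:vector} is correct, and its complexity is $D_{2m}(dq^2)$.

We would like to apply it to the base-$q$ digits of the $n_i$. Because of carries, the digits need not form a
progression. The usual remedy is to confine the fractional parts $\{n_i/q^j\}$ to an interval of length $2^{-m}$. This
costs $m$ bits per digit and leads to \eqref{eq:rankin}. No longer interval will do. Indeed, the polynomial
\[
X(i)=2^{-m}\sum_{e=1}^m(-2)^{e-1}\binom ie
\]
has degree $m$, and its fractional parts at $i=0,1,2,\dots$ are $0,2^{-m},0,2^{-m},\dots$, which is not a progression
of degree $m$.

Matters are different if the players already know these fractional parts approximately. Then it suffices to keep away
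from the points where a carry occurs, a condition that most numbers satisfy.

\begin{lemma}\label{lem:carry}
Let $d\ge2^m$ and $\eta=1/(8d)$. Let $n_0,\dots,n_{k-1}$ be nonnegative integers that form a progression of degree $m$.
Suppose that for all $0\le i<k$ and $1\le j\le d$,
\[
\Big\|\frac{n_i-n_0}{q^j}\Big\|\le\eta\qquad\text{and}\qquad \eta\le\Big\{\frac{n_i}{q^j}\Big\}\le1-\eta .
\]
Then the vectors of the $d$ lowest base-$q$ digits of the $n_i$ form a progression of degree $m$.
\end{lemma}

\begin{proof}
Put $f_j(i)=\lfloor n_i/q^j\rfloor$ and $u_j(i)=\{n_i/q^j\}$. For $1\le j\le d$, the difference $u_j(i)-u_j(0)$ is within
$\eta$ of an integer and has absolute value at most $1-2\eta$. So its absolute value is at most $\eta$. The polynomial
$(1-z)^{m+1}$ annihilates $f_j+u_j$ and the constant sequences. Therefore the integers $((1-z)^{m+1}f_j)(i)$ have
absolute value at most $2^{m+1}\eta<1$, and they vanish. Thus $f_1,\dots,f_d$ are progressions of degree $m$, as is
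$f_0$. The digits are $f_{j-1}-qf_j$ for $1\le j\le d$.
\end{proof}

It remains to create the common knowledge that Lemma~\ref{lem:carry} assumes. For this purpose we use an interval
longer than $2^{-m}$, and we tolerate periodic behavior such as that of the example above. For a polynomial $Q$, let
$V_Q$ be the space of real sequences on $\Z$ that $Q$ annihilates.

\begin{definition}\label{def:filter}
A \emph{filter of degree $m$} consists of a number $0<\lambda<1$ and a finite family $\cQ\subseteq\Z[z]$ with the
following properties.
\begin{enumerate}
\item[(a)] Each $Q\in\cQ$ has leading coefficient $\pm1$, is divisible by $(1-z)^{m+1}$, and has only roots of unity as
roots.
\item[(b)] Let $X$ be a real polynomial of degree at most $m$, and suppose that $y(i)=\{X(i)\}$ is less than $\lambda$
for all $0\le i<k$. Then some $Q\in\cQ$ annihilates $y(0),\dots,y(k-1)$.
\item[(c)] The linear span $W$ of the sequences $y^2$, with $y\in V_Q$ and $Q\in\cQ$, has dimension at most $k$.
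\end{enumerate}
The \emph{price} of the filter is $\log(1/\lambda)$.
\end{definition}

Each $V_Q$ contains the polynomials of degree at most $m$. By polarization, $W$ contains $V_Q$ and all polynomials of
degree at most $2m$. In particular $\deg Q\le k$ and $2m<k$.

\begin{lemma}\label{lem:share}
For every filter of degree $m$ there are positive integers $M,K,d_0$ such that the following holds for all $d\ge d_0$.
Let $X_1,\dots,X_d$ be real polynomials of degree at most $m$, and put $y_j(i)=\{X_j(i)\}$. Suppose that for all
$0\le i<k$ we have $y_j(i)<\lambda$ for every $j$, and
\[
\Big|\sum_{j=1}^dy_j(i)^2-\sum_{j=1}^dy_j(0)^2\Big|\le d^{-K}.
\]
Then $\|M(X_j(i)-X_j(0))\|\le1/(8d)$ for all $0\le i<k$ and all $j$.
\end{lemma}

\begin{proof}
Implied constants depend only on $k$, $m$ and the filter. By (a), there are positive integers $R,r$ such that every
$Q\in\cQ$ divides $(1-z^R)^r$. So on each residue class modulo $R$, a member of $V_Q$ is a polynomial of degree less
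than $r$, and a member of $W$ is a polynomial of degree less than $2r$. We take
\[
M=m!\,R^m,\qquad K=4r+1.
\]

By (b), the sequence $y_j(0),\dots,y_j(k-1)$ is annihilated by some $Q\in\cQ$, which may depend on $j$. Extend it by this
recurrence to a sequence $\tilde y_j\in V_Q$. The sequence $\tilde y_j-X_j$ lies in $V_Q$ and takes integer values at
$0,\dots,k-1$. Since $Q$ has integer coefficients and leading coefficient $\pm1$,
\begin{equation}\label{eq:congruent}
\tilde y_j(i)\equiv X_j(i)\pmod 1\qquad\text{for all }i\ge0.
\end{equation}

The space $W$ is invariant under shifts. By (c) and the Cayley--Hamilton theorem, its members satisfy a monic linear
recurrence of order at most $k$. If $w\in W$ vanishes at $0,\dots,k-1$, it therefore vanishes at all $i\ge0$, and
then everywhere, being a polynomial on each residue class. So $\max_{0\le l<k}|w(l)|$ is a norm on $W$. Expanding $w$ in
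a fixed basis of $W$, we get
\[
|w(i)|=O\big((1+i)^{2r}\big)\cdot\max_{0\le l<k}|w(l)|\qquad(w\in W,\ i\ge0).
\]
Apply this to $w(i)=\sum_j\tilde y_j(i)^2-\sum_jy_j(0)^2$. For $0\le i\le rRd^2$ it gives $|w(i)|=O(d^{4r-K})$, which is at
most $1$ when $d$ is large. Since $\sum_jy_j(0)^2\le d$, it follows that
\[
|\tilde y_j(i)|\le\sqrt{d+1}\qquad\text{for all }j\text{ and all }0\le i\le rRd^2 .
\]

Fix $j$. Let $g$ be the polynomial of degree less than $r$ such that $g(u)=\tilde y_j(Ru)$ for $u\in\Z$. The polynomial
$v\mapsto g(d^2v)$ is bounded by $\sqrt{d+1}$ at $v=0,\dots,r-1$, so its coefficients are $O(\sqrt d)$. Hence
$|g(u)-g(0)|=O(d^{-3/2})$ for $1\le u\le m$. By \eqref{eq:congruent},
\[
\|X_j(Ru)-X_j(0)\|=O(d^{-3/2})\qquad(1\le u\le m).
\]
Lagrange interpolation at $0,R,\dots,mR$ gives
\[
M\big(X_j(i)-X_j(0)\big)=\sum_{u=1}^m\Bigg(M\prod_{\substack{0\le v\le m\\ v\ne u}}\frac{i-Rv}{R(u-v)}\Bigg)
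\big(X_j(Ru)-X_j(0)\big).
\]
The coefficients in the large parentheses are integers, because $u!\,(m-u)!$ divides $m!$. They are $O(1)$ for
$0\le i<k$. So $\|M(X_j(i)-X_j(0))\|=O(d^{-3/2})$, and this is at most $1/(8d)$ when $d$ is large.
\end{proof}

We next estimate how cheap a filter can be. Item (i) below is the price that Rankin pays.

\begin{lemma}\label{lem:price}
There is a filter of degree $m$
\begin{enumerate}
\item[(i)] of price $m$, if $k\ge2m+1$;
\item[(ii)] of price $\log(1+1/B)$, if $m=1$ and $B$ is a positive integer with $k\ge B^2-B+3$;
\item[(iii)] of price $\log3$, if $m=2$ and $k\ge8$, and of price $\log10$, if $m=4$ and $k\ge14$;
\item[(iv)] of price at most $3mt/h$, if $h$ is an integer with $1\le h\le m$ and $k\ge24mh^3t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ and $y$ be as in Definition~\ref{def:filter}(b). We use the following observation repeatedly.
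\begin{equation}\label{eq:short}
\text{If $F\in\Z[z]$ is divisible by $(1-z)^{m+1}$ and $\lambda\|F\|_1\le2$, then $F$ annihilates $y$.}
\end{equation}
Indeed, $F$ annihilates $X$, so $Fy$ takes integer values. As $F(1)=0$, the positive coefficients of $F$ sum to
$\|F\|_1/2$ and the negative ones to $-\|F\|_1/2$. Since $0\le y(i)<\lambda$, we get $|(Fy)(i)|<1$.

\smallskip
(i) Take $\cQ=\{(1-z)^{m+1}\}$ and $\lambda=2^{-m}$. Property (b) holds by \eqref{eq:short}, and $W$ is the space of
polynomials of degree at most $2m$.

\smallskip
(ii) Take $\cQ=\{(1-z)(1-z^b):1\le b\le B\}$ and $\lambda=B/(B+1)$. Let $\alpha$ be the slope of $X$. By Dirichlet's
theorem there are $1\le b\le B$ and a real $\varepsilon\equiv b\alpha\pmod1$ with $|\varepsilon|\le1/(B+1)$. The number
$y(i+b)-y(i)-\varepsilon$ is an integer, and its absolute value is less than $\lambda+1/(B+1)=1$. So
$y(i+b)-y(i)=\varepsilon$ for all $0\le i<k-b$, and $(1-z)(1-z^b)$ annihilates $y$.

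For this $Q$, the space $V_Q$ is spanned by the sequence $i$ and the sequences of period $b$. Hence $W$ lies in the
complex span of $i^2$, $\zeta^i$ and $i\zeta^i$, where $\zeta$ ranges over the roots of unity of order at most $B$. There
are at most $1+B(B-1)/2$ such roots, so $\dim W\le B^2-B+3$.

\smallskip
(iii) Let $\cQ$ consist of $Q=(1-z)^m(1-z^2)$. The space $V_Q$ is spanned by $1,i,\dots,i^m$ and $(-1)^i$, so
$\dim W\le3m+2$. For $m=2$ and $m=4$ we have, respectively,
\[
Q=1-2z+2z^3-z^4,\qquad Q=1-4z+5z^2-5z^4+4z^5-z^6 .
\]
By \eqref{eq:short} we may take $\lambda=1/3$ and $\lambda=1/10$.

\smallskip
(iv) Put $s=\lceil(m+1)/h\rceil$, $\ell=2h^2t$ and $\lambda=\ell^{-s}$. Then $s\le3m/h$, so the hypothesis gives
\begin{equation}\label{eq:room}
2s\ell^2\le k .
\end{equation}
In particular $\ell+1\le k\le2^t$, and the price is $s\log\ell\le3mt/h$.

We start with a classical pigeonhole argument (see \cite{BI}). There are $2^\ell$ polynomials of degree less than $\ell$
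with coefficients in $\{0,1\}$. Each of the first $h$ Taylor coefficients of such a polynomial at $z=1$ is an integer
between $0$ and $\ell^h$. Since $2^\ell>(\ell+1)^{h^2}$, two of the polynomials agree in all $h$ of them. Subtract one
from the other and divide by a power of $z$. This gives a polynomial $F$ with coefficients in $\{0,\pm1\}$ such that
\[
\deg F<\ell,\qquad F(0)\ne0,\qquad (1-z)^h\mid F .
\]

Let $G$ be the monic greatest common divisor of $F(z),F(z^2),\dots,F(z^\ell)$ in $\mathbb{Q}[z]$, and let
$\cQ=\{G^s\}$. If $\zeta$ is a root of $G$, then $\zeta\neq0$ and $\zeta,\zeta^2,\dots,\zeta^\ell$ are all roots of $F$.
Two of these powers must coincide, so $\zeta$ is a root of unity. Thus $G$ is a product of cyclotomic polynomials. It is
divisible by $(1-z)^h$, and $hs\ge m+1$. This proves (a).

For (b), put $H_a(z)=F(z^a)^s$ for $1\le a\le\ell$. Each $H_a$ is divisible by $(1-z)^{m+1}$ and satisfies
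$\|H_a\|_1\le\ell^s$, so it annihilates $y$ by \eqref{eq:short}. Extend $y$ to a sequence $\tilde y$ on $\Z$ that is
annihilated by $H_1$. The sequence $H_a\tilde y$ is also annihilated by $H_1$, and it vanishes at $k-\deg H_a$ consecutive
integers. By \eqref{eq:room},
\[
k-\deg H_a\ge s\ell^2>\deg H_1 .
\]
As $H_1(0)\neq0$, it follows that $H_a\tilde y$ is identically zero. By B\'ezout's identity, $\tilde y$ is annihilated by
the greatest common divisor of $H_1,\dots,H_\ell$, which is $G^s$.

For (c), let $\mu(\zeta)$ be the multiplicity of $\zeta$ as a root of $G^s$. There are at most $\ell$ distinct roots, and
their multiplicities sum to at most $s\ell$. The space $V_{G^s}$ lies in the complex span of the sequences $i^e\zeta^i$
with $e<\mu(\zeta)$. So $W$ lies in the span of the sequences $i^e(\zeta\xi)^i$ with $e<\mu(\zeta)+\mu(\xi)$, where
$\zeta$ and $\xi$ range over the roots. Hence
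\[
\dim W\le\sum_{\zeta,\xi}\big(\mu(\zeta)+\mu(\xi)\big)\le2s\ell^2\le k. \qedhere
\]
\end{proof}

We can now assemble the protocol. Fix a filter of degree $m$ and price $c=\log(1/\lambda)$, and let $M,K,d_0$ be as in
Lemma~\ref{lem:share}. Let $d$ and $q$ be integers with
\begin{equation}\label{eq:dq}
d\ge\max(d_0,2^m),\qquad q\ge4d,\qquad q^d\ge N,
\end{equation}
and let $\eta=1/(8d)$. A \emph{shift} is a pair $(\theta,\sigma)\in[0,1)^d\times[q^d]$. Given a shift and $n\in[N]$, let
$Y(n)\in[0,1)^d$ be the vector with coordinates
\[
Y_j(n)=\Big\{\frac{n}{Mq^j}+\theta_j\Big\},
\]
and let $v(n)\in[q]^d$ consist of the $d$ lowest base-$q$ digits of $n+\sigma$. We say that the shift \emph{suits} $n$ if
\[
Y_j(n)<\lambda\qquad\text{and}\qquad\eta\le\Big\{\frac{n+\sigma}{q^j}\Big\}\le1-\eta\qquad\text{for all }1\le j\le d .
\]
By a standard covering argument (Proposition~\ref{prop:cover} below), there is a list of $O(2^{cd}\log N)$ shifts such that
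every $n\in[N]$ is suited by one of them. The players agree on such a list in advance.

\bigskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
\begin{protocol}\label{prot:main}
\textsf{A protocol for $\Eq(m,N)$}
\begin{enumerate}
\item $P_0$ names a shift on the list that suits $n_0$. Each $P_i$ checks that it suits $n_i$.
\item $P_0$ posts $\lfloor d^K|Y(n_0)|^2\rfloor$. Each $P_i$ checks that it equals $\lfloor d^K|Y(n_i)|^2\rfloor$.
\item The players run Protocol~\ref{prot:vector} on $v(n_0),\dots,v(n_{k-1})$.
\end{enumerate}
They accept if all the checks succeed and Protocol~\ref{prot:vector} accepts.
\end{protocol}
\end{minipage}}
\bigskip

This is a one-round protocol, since $P_0$ can post the three messages together and all the players apply the same test to
their own numbers. It accepts when the $n_i$ are equal. Conversely, suppose that it accepts, and write $n_i=p(i)$ with
$\deg p\le m$. By the first two steps, Lemma~\ref{lem:share} applies to the polynomials $X_j=p/(Mq^j)+\theta_j$. It gives
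\[
\Big\|\frac{n_i-n_0}{q^j}\Big\|\le\eta\qquad(0\le i<k,\ 1\le j\le d).
\]
So Lemma~\ref{lem:carry} applies to the numbers $n_i+\sigma$, and the vectors $v(n_i)$ satisfy the promise of
Protocol~\ref{prot:vector}. They are therefore equal. This means that the $n_i$ are congruent modulo $q^d$, and as
$q^d\ge N$, they are equal too.

The second message takes at most $d^{K+1}$ values. Adding up the three steps, we obtain for $N\ge4$
\begin{equation}\label{eq:rec}
D_m(N)\le cd+D_{2m}(dq^2)+O(\log d+\log\log N),
\end{equation}
where the implied constant depends only on $k$ and the filter.

We apply \eqref{eq:rec} with $m=1,2,4,\dots,2^{t-2}$. For each of these, $2m\le2^{t-1}<k$, so Lemma~\ref{lem:price}(i) is
available. Let $c_j$ be the least price that Lemma~\ref{lem:price} provides in degree $2^j$, and define
\begin{equation}\label{eq:Ck}
\beta=\big(2^{t-1}c_0c_1\cdots c_{t-2}\big)^{1/t},\qquad C_k=t\beta .
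\end{equation}
Write $L=\log N$ and $N^{(0)}=N$. For $0\le j\le t-2$, choose
\[
d^{(j)}=\Big\lceil\frac{\beta L^{1/t}}{c_j}\Big\rceil,\qquad
q^{(j)}=\Big\lceil\big(N^{(j)}\big)^{1/d^{(j)}}\Big\rceil,\qquad
N^{(j+1)}=d^{(j)}\big(q^{(j)}\big)^2 .
\]
Then $\log N^{(j+1)}=2\log N^{(j)}/d^{(j)}+O(\log L)$, and by induction
\[
\log N^{(j)}=(1+o(1))\,L^{1-j/t}\prod_{l<j}\frac{2c_l}{\beta}\qquad(0\le j\le t-1).
\]
In particular $\log q^{(j)}=\Omega(L^{1/t})$ for $j\le t-2$, so \eqref{eq:dq} holds at every level when $N$ is large.
Also $\log N^{(t-1)}=(\beta+o(1))L^{1/t}$. At the last level we use singletons. Thus
\[
D_1(N)\le\sum_{j=0}^{t-2}c_jd^{(j)}+\log N^{(t-1)}+O(\log L)=(C_k+o(1))L^{1/t}.
\]

We are left with estimating $C_k$. Substituting $2^j$ for $c_j$ in \eqref{eq:Ck} gives exactly $R_k$. Since
$c_j\le2^j$ for all $j$, we have $C_k\le c_0^{1/t}R_k$. So the first bound in the theorem follows from $c_0\le0.84^t$, which
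we verify by Lemma~\ref{lem:price}(ii). For $t=3,4,5$ we have $k\ge5,9,17$, and we may take $B=2,3,4$. Indeed,
\[
\log\tfrac32<0.585<0.84^3,\qquad\log\tfrac43<0.416<0.84^4,\qquad\log\tfrac54<0.322<0.84^5 .
\]
For $t\ge6$ take $B=\lfloor2^{(t-1)/2}\rfloor$. Then $B\ge5$, so $B^2-B+3\le2^{t-1}<k$ and $B\ge\frac56\,2^{(t-1)/2}$. Hence
\[
c_0\le\frac{\log e}{B}<2.5\cdot2^{-t/2}<0.84^t,
\]
where the last step uses $(0.84\sqrt2)^6>2.8$. The table in the introduction is obtained from \eqref{eq:Ck} by using
items (i), (ii) and (iii) together.

For the second bound, let $m=2^j$ and $A=(k/(24mt^2))^{1/3}$. If $A\ge1$, apply Lemma~\ref{lem:price}(iv) with
$h=\lfloor\min(m,A)\rfloor$. If $A<1$, apply (i). In either case $c_j\le6t\max(1,m/A)$. As $k>2^{t-1}$, this gives
\[
\log c_j\le\max\Big(0,\frac{4j-t}{3}\Big)+\frac53\log t+O(1),
\]
with an absolute implied constant. The maximum is nondecreasing in $j$, so
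\[
\frac1t\sum_{j=0}^{t-2}\max\Big(0,\frac{4j-t}{3}\Big)\le t\int_{1/4}^1\frac{4u-1}{3}\,du=\frac{3t}{8}.
\]
By \eqref{eq:Ck}, $C_k=O(t^{8/3}\,2^{3t/8})=O(k^{3/8}\log^3k)$.

The proof of Theorem~\ref{thm:protocol} is complete once we supply the list of shifts.

\begin{proposition}\label{prop:cover}
Assume \eqref{eq:dq}. There is a list of $\lceil2\lambda^{-d}(1+\ln N)\rceil$ shifts such that every $n\in[N]$ is suited by
at least one of them.
\end{proposition}

\begin{proof}
Fix $n$, and choose $\theta$ and $\sigma$ uniformly and independently. The conditions $Y_j(n)<\lambda$ depend only on
$\theta$, and they all hold with probability $\lambda^d$. For each $1\le j\le d$, the number $n+\sigma$ is uniformly
distributed modulo $q^j$. So $\{(n+\sigma)/q^j\}$ falls outside $[\eta,1-\eta]$ with probability at most
$2\eta+1/q\le1/(2d)$. By the union bound, the conditions on $\sigma$ all hold with probability at least $1/2$.

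Thus a random shift suits $n$ with probability at least $\lambda^d/2$. If the shifts on the list are chosen independently,
the probability that none of them suits $n$ is at most $e^{-1-\ln N}<1/N$. With positive probability this happens for no
$n\in[N]$.
\end{proof}

\section{Discussion}

The exponent $1/t$ in Theorem~\ref{thm:sets} is the same as Rankin's, and we do not know whether it can be lowered for any
$k$. Nor does our argument improve on \cite{EHPS,ER} for $k=3,4$, since our cheaper filters need at least five terms.

We see no reason to believe that $k^{3/8}$ is the right order for the constant. The loss comes from property (c), where
squaring creates a new frequency for every pair of old ones. Here is a heuristic that points to something better. The
polynomials of degree $m$ produce only $k^{O(m^2)}$ patterns of carries on $k$ points, and a restriction that costs $c$ bits
per digit should eliminate all but a $2^{-ck}$ fraction of the unstructured ones. This suggests a price of about $m^2/k$, up
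to logarithmic factors. Substituting that price in \eqref{eq:Ck} leads to the following.

\begin{conjecture}
Promise-equality for $k$-term progressions has one-round protocols of complexity $(C'_k+o(1))(\log N)^{1/t}$, where
$\log C'_k/\log k\to0$ as $k\to\infty$.
\end{conjecture}

By Claim~\ref{claim}, this would give a corresponding statement about sets.

\begin{conjecture}
For every $\varepsilon>0$ and all sufficiently large $k$, there is an $N_0$ such that
\[
\rho_k(N)\ge2^{-k^{\varepsilon}(\log N)^{1/t}}\qquad\text{for all }N\ge N_0 .
\]
\end{conjecture}

\paragraph{Remark}
Several of our ingredients have precedents. The recursion on the degree is Rankin's \cite{Ra}, and working with randomly
shifted fractional parts follows \cite{GW,OB}. The aim of making the carries cheaper, and the passage from
suitable inputs to all inputs, are taken from \cite{LS}. The construction of \cite{EHPS} already tolerates differences of
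order two on the torus. Dirichlet's theorem is used to find subprogressions with small steps in constructions for van der
Waerden numbers \cite{GrW}, and \cite{FH} treats progressions that wrap around in very dense sets. What is added here is the
separation of each level of the recursion into a coarse step and a carry-free step, together with the filters that make the
coarse step cheap.

\end{document}
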